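# The round complexity of approximate LOCC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every operation in the closure of bipartite LOCC can be implemented to diamond-norm error $\varepsilon$ in $O((d^2/\varepsilon)\log(d/\varepsilon))$ rounds, where $d$ is the smaller local input dimension. We also show that $(d^2/\varepsilon)^{1-o(1)}$ rounds can be necessary. The upper bound extends to any number of parties. Consequently, the distance from an operation to LOCC and the optimal LOCC probability of state discrimination are computable.

## 1. Introduction

An $r$-round protocol of local operations and classical communication (LOCC) is a finite tree of depth at most $r$. At each internal node, one party applies a local instrument and broadcasts the outcome. At each leaf, the parties apply local channels and output a label determined by the leaf. All systems are finite-dimensional.

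Fix the input spaces, output spaces and labels. Following [3], let $\mathrm{LOCC}_r$ be the set of instruments implemented in $r$ rounds, and let $\overline{\mathrm{LOCC}}$ be the closure of their union. We view instruments as channels and put $\operatorname{dist}(\mathcal J,\mathcal J')=\frac12\|\mathcal J-\mathcal J'\|_\diamond$.

How many rounds suffice to approximate every element of $\overline{\mathrm{LOCC}}$? Without an effective answer, a search over protocols cannot tell when it is close to optimal.

### Previous results

The hierarchy $\mathrm{LOCC}_r$ is strict, and LOCC is not closed even for two qubits [2, 3]. Fu, Leung and Mančinska [4] observed that "almost nothing is known" about the number of messages needed, "especially when a small probability of error is allowed."

- **Upper bounds.** One-way communication suffices for bipartite pure-state conversion [5]. Leung, Winter and Yu [6] bound the number of outcomes per round, but not the number of rounds.
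- **Lower bounds.** Perfect discrimination of $d\times d$ states can require $\Omega(d)$ rounds [7]. Liu, George and Chitambar [8] give a tight tradeoff between rounds and success probability for random-party distillation of the three-qubit W state.
- **Algorithms.** Dutra, Ohst, Nguyen and Gühne [9] give a convergent semidefinite hierarchy for one-round measurements.

To my knowledge, the only general convergence statement was the ineffective one given by compactness, and optimization over unrestricted LOCC was not known to be computable.

### New results

**Theorem 1.** Suppose there are $k+1\ge2$ parties, all but one of whom have input dimension at most $d$, where $d\ge2$. For every $\mathcal J\in\overline{\mathrm{LOCC}}$ and $r\ge2$, there is $\mathcal J'\in\mathrm{LOCC}_r$ with
$$\operatorname{dist}(\mathcal J,\mathcal J')\le 1200\,k^2d^2\,\frac{\ln r}{r}.$$

The bound is independent of the largest input dimension, the output dimensions and the number of labels.

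**Theorem 2.** Given an instrument with rational Choi matrices and a rational $\varepsilon>0$, its distance to $\overline{\mathrm{LOCC}}$ can be computed to within $\varepsilon$. The supremum LOCC probability of discriminating a rational ensemble can be computed to within $\varepsilon$ in time
$$(D/\varepsilon)^{O(\sum_i d_i^2)}\cdot\mathrm{poly}(\text{input length}),$$
where $d_i\ge2$ are the local dimensions and $D=\prod_i d_i$.

**Theorem 3.** For every $\gamma>0$ there are $d_0,\varepsilon_0>0$ with the following property. For all $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$, there is a bipartite finite-round LOCC instrument, with Alice's input of dimension $d$, whose every $\varepsilon$-approximation needs at least $(d^2/\varepsilon)^{1-\gamma}$ rounds.

Thus the exponents of $d$ and $r$ in Theorem 1 are simultaneously optimal. Bob's dimension in Theorem 3 grows with $d$ and $1/\varepsilon$. We do not determine the optimal rate when both dimensions are fixed.

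### Method

The starting point is the *bundling* idea with which Braverman and Schneider [1] proved that information complexity is computable. A party sends a bundle of weak signals before they are needed. Only the unused signals cause a loss, and a bounded potential limits the number of bundles.

Their argument uses the commutativity of classical signals and needs exponentially many kinds of bundle. We replace all of these by one weak Gaussian measurement, and analyze it through its effect on value functions. Averaging over its outcome turns approximate concavity into a second-derivative bound, which a log-determinant potential absorbs.

The use of separately concave value functions follows Aumann–Hart [10] and Ma–Ishwar [11]. The lower bound borrows ideas from the buzzer protocol for AND [12] and from depth-robust graphs [13].

## 2. Value functions

Number the parties $0,\dots,k$, with $d_1,\dots,d_k\le d$. Let $\mathcal L_s$ consist of the instruments implementable with at most $s$ messages in total from parties $1,\dots,k$ on each branch. Party $0$ speaks for free. Merging its consecutive messages gives $\mathcal L_s\subseteq\mathrm{LOCC}_{2s+1}$. Each $\mathcal L_s$ is convex, because party $0$ can announce a coin toss. Put $\mathcal L_\infty=\bigcup_s\mathcal L_s$.

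A *test* is a functional
$$T(\mathcal J)=\operatorname{tr}[H(\mathcal J\otimes\mathrm{id})(\omega)],$$
where $0\le H\le I$ and $\omega$ is a state on the input and a reference system. Tests form a convex set, since the reference can hold a flag. A reference of the same dimension as the input suffices, so this set is compact. By the minimax theorem, every convex set $\mathcal L$ of instruments satisfies
$$\operatorname{dist}(\mathcal J,\mathcal L)=\max_T\Big(T(\mathcal J)-\sup_{\mathcal L}T\Big).\tag{1}$$
We therefore need to bound
$$e(s)=\sup_T\Big(\sup_{\mathcal L_\infty}T-\sup_{\mathcal L_s}T\Big).$$

Fix a test. For a tuple $A=(A_0,\dots,A_k)$ of positive semidefinite local operators, define
$$\omega_A=\Big(\bigotimes_i\sqrt{A_i}\Big)\omega\Big(\bigotimes_i\sqrt{A_i}\Big),\qquad P(A)=\operatorname{tr}\omega_A,$$
$$u_s(A)=\sup_{\mathcal J\in\mathcal L_s}\operatorname{tr}[H(\mathcal J\otimes\mathrm{id})(\omega_A)].$$
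The function $P$ is multilinear. Each $u_s$ is continuous and homogeneous of degree one in each variable, and $0\le u_s\le P$. Normalizing $\omega_A$ gives another test, so
$$u_\infty-u_s\le e(s)P.\tag{2}$$

Write $A[i\leftarrow B]$ for the tuple with $A_i$ replaced by $B$. A *split* is a finite decomposition $A_i=\sum_jB_j$ with $B_j\ge0$. The Kraus operators $B_j^{1/2}A_i^{-1/2}$, completed on $\ker A_i$, take $\omega_A$ to $\omega_{A[i\leftarrow B_j]}$. Hence
$$\sum_j u_s(A[i\leftarrow B_j])\le\begin{cases}u_s(A)&i=0,\\u_{s+1}(A)&i\ge1.\end{cases}\tag{3}$$

The *effect* of a completely positive map $\Lambda$ is $\Lambda^*(I)$. By polar decomposition of a Stinespring operator, a map with effect $B$ is conjugation by $\sqrt B$ followed by a channel. So a leaf whose cumulative local maps have effects $A$ contributes at most $u_0(A)$ to the test.

## 3. The upper bound

### 3.1 A Gaussian bundle

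In dimension $n$, and for $0<p\le1/2$, let
$$W=aI+bG,\qquad a=\sqrt{1-p},\quad b=\sqrt{p/n},$$
where $G$ has independent standard complex Gaussian entries. Then
$$\mathbb E\,W^\dagger AW=\mathbb E\,WAW^\dagger=\mathcal D(A):=(1-p)A+p\operatorname{tr}(A)I/n.$$
Thus $W$ is the Kraus operator of a weak measurement.

**Lemma 4.** Let $F$ be a Borel function on positive semidefinite matrices, with $0\le F\le\ell$ for a linear functional $\ell$. Let $A>0$, let $\Delta$ be Hermitian, and put $\theta=\|A^{-1/2}\Delta A^{-1/2}\|_F$. Then $\phi(t)=\mathbb E F(W^\dagger(A+t\Delta)W)$ is smooth near $0$, and
$$\phi''(0)\ge-\frac{8n}{p}\,\theta^2\,\ell(\mathcal D(A)).$$

*Proof.* All matrix norms in this proof are Frobenius norms. The positive matrix
$$R_t=A^{-1/2}\big(A^{1/2}(A+t\Delta)A^{1/2}\big)^{1/2}A^{-1/2}$$
satisfies $R_tAR_t=A+t\Delta$. Writing $R_t=I+tX+t^2Y+O(t^3)$ gives
$$XA+AX=\Delta,\qquad YA+AY=-XAX.$$

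In an eigenbasis of $A$ we have $X_{ij}=\Delta_{ij}/(\lambda_i+\lambda_j)$. Therefore $\|X\|\le\theta/2$, and $C=A^{1/2}XA^{-1/2}$ has $\|C\|\le\theta$. The same estimate for the second equation gives $\|Y\|\le\|C^\dagger C\|/2\le\theta^2/2$. It follows that $U_t:=R_t^{-1}=I-tX+t^2V+O(t^3)$, where $V=X^2-Y$ and $\|V\|\le3\theta^2/4$.

Changing variables from $R_tW$ to $W$ gives $\phi(t)=\mathbb E[F(W^\dagger AW)L_t]$, where
$$L_t=(\det U_t)^{2n}\exp\big(\|G\|^2-\|U_tW-aI\|^2/b^2\big).$$
Gaussian decay justifies differentiation under the expectation. For Hermitian $U$, set
$$\Xi(U)=-\frac{2a}{b}\operatorname{Re}\operatorname{tr}(G^\dagger U)-2\big(\operatorname{tr}(G^\dagger UG)-n\operatorname{tr}U\big).$$
Expanding the logarithm,
$$\ln L_t=-t\,\Xi(X)+t^2\big(\Xi(V)-n\|X\|^2-\|XW\|^2/b^2\big)+O(t^3).$$
Dropping the nonnegative term $\Xi(X)^2$ from $L_0''$, we get
$$L_0''\ge-\Gamma,\qquad \Gamma=2|\Xi(V)|+2n\|X\|^2+2\|XW\|^2/b^2.$$

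The two terms of $\Xi(V)$ are centered and uncorrelated, so
$$\mathbb E\,\Xi(V)^2=(2a^2/b^2+4n)\|V\|^2\le(4n/p)\|V\|^2.$$
Every real Gaussian $\xi$, centered or not, satisfies $\mathbb E\xi^4\le3(\mathbb E\xi^2)^2$. By Minkowski's inequality, the squared length of a Gaussian vector therefore has $L^2$ norm at most $\sqrt3$ times its mean. This applies to $\|XW\|^2$, whose mean is $\|X\|^2$, and to $\ell(W^\dagger AW)$. Hence
$$\|\Gamma\|_{L^2}\le\Big(3+\frac12+\frac{\sqrt3}2\Big)\frac np\theta^2,\qquad \|F(W^\dagger AW)\|_{L^2}\le\sqrt3\,\ell(\mathcal D(A)).$$
Cauchy–Schwarz finishes the proof. ∎

### 3.2 If one more message helps little, so do arbitrarily many

**Lemma 5.** Assume the input marginal of $\omega$ is positive definite. Let $v$ be continuous and homogeneous of degree one in each variable, with $u_0\le v\le P$. Suppose $v$ is superadditive in $A_0$, and every split with $i\ge1$ satisfies
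$$\sum_jv(A[i\leftarrow B_j])\le v(A)+cP(A).$$
Then, for $0<p\le1/2$ and $\mathbf I=(I,\dots,I)$,
$$u_\infty(\mathbf I)\le v(\mathbf I)+2kp+\frac{9ckd^2}{p}\ln\frac dp.$$

*Proof.* For $i\ge1$, let $v_i(A)$ be the supremum of $\sum_jv(A[i\leftarrow B_j])$ over all splits. It is homogeneous in each variable and superadditive in $A_i$. The difference $h_i=v_i-v$ lies between $0$ and $cP$. Parametrizing splits as $B_j=\sqrt{A_i}M_j\sqrt{A_i}$, with $(M_j)$ a POVM, shows that $v_i$ is lower semicontinuous and hence Borel.

Take independent Gaussian bundles $W_1,\dots,W_k$ and define
$$(SF)(A)=\mathbb E\,F(A_0,W_1^\dagger A_1W_1,\dots,W_k^\dagger A_kW_k).$$
The operator $S$ preserves homogeneity and superadditivity in each variable. Put $Q=SP$ and $Q_0(A)=Q(A_0,I,\dots,I)$. On tuples with $A_0\ne0$ and $A_1,\dots,A_k>0$, define
$$\Psi=Q\Big(\ln\frac Q{Q_0}-\sum_{i=1}^k\frac{\ln\det A_i}{d_i}\Big),\qquad K=\frac{8cd^2}{p}.$$
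The function $\Psi$ is homogeneous of degree one in each variable, and $\Psi(\mathbf I)=0$.

*The function $Sv-K\Psi$ is superadditive in every variable.* For $A_0$, this follows from joint convexity of $x\ln(x/y)$. For $i\ge1$, consider a line $A_i+t\Delta$ along which $Q$ is constant, and put $\theta=\|A_i^{-1/2}\Delta A_i^{-1/2}\|_F$. Apply Lemma 4 to $h_i$ averaged over the other bundles. At $t=0$ this gives
$$(Sh_i)''\ge-\frac{8cd_i}{p}Q\theta^2,\qquad\text{while}\qquad \Psi''=\frac{Q\theta^2}{d_i}.$$
So $Sh_i+K\Psi$ is convex in $A_i$ on the slice $Q=1$. By homogeneity it is subadditive in $A_i$. The claim follows because $Sv-K\Psi=Sv_i-(Sh_i+K\Psi)$.

*Applying this to a protocol.* Take any finite protocol, implementing $\mathcal J$. Label each node by the tuple $A$ of effects of its cumulative local maps, omitting nodes with a zero effect. Each message is a split. This remains true for the tuples
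$$\hat A=(A_0,\mathcal D(A_1),\dots,\mathcal D(A_k)).$$
For $i\ge1$, the matrix $\hat A_i$ has condition number at most $d/p$. Also $Q(\hat A)\le Q_0(\hat A)\prod_{i\ge1}\|\hat A_i\|_{\rm op}$. Thus $\Psi(\hat A)\le k\ln(d/p)\,Q(\hat A)$. The values $Q(\hat A)$ sum to $1$ over the leaves, so superadditivity gives
$$\sum_{\rm leaves}Sv(\hat A)\le Sv(\mathbf I)+Kk\ln(d/p).\tag{4}$$

To bound the right side, suppose $A_i=I$. Jensen's inequality for the concave function $v_i$ gives
$$\mathbb E\,v(A[i\leftarrow W_i^\dagger W_i])\le v_i(A)\le v(A)+cP(A).$$
Applying this to $i=1,\dots,k$ in turn yields $Sv(\mathbf I)\le v(\mathbf I)+kc$.

To bound the left side, let each party $i\ge1$ first conjugate by $W_i$, then apply $\mathcal D$, then apply its cumulative map at a given leaf. The resulting effect is $W_i^\dagger\hat A_iW_i$. Using $v\ge u_0$, averaging, and summing over leaves gives
$$\sum_{\rm leaves}Sv(\hat A)\ge T\big(\mathcal J\circ(\mathrm{id}\otimes\mathcal D^2\otimes\dots\otimes\mathcal D^2)\big)\ge T(\mathcal J)-2kp.$$
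Substitute both estimates into (4) and take the supremum over $\mathcal J$. ∎

### 3.3 Proof of Theorem 1

Let $v=\frac1s\sum_{t=s}^{2s-1}u_t$. By (3), a split by party $0$ gains nothing, and any other split gains at most $(u_{2s}-u_s)/s$. By (2), Lemma 5 applies with $c=e(s)/s$. We have $v\le u_{2s}$, and tests with positive definite input marginal are dense. Therefore
$$e(2s)\le2kp+\frac{9kd^2\ln(d/p)}{ps}\,e(s).$$

For $s\ge2$, choose $p=36kd^2(\ln s)/s$. Then $d/p\le s$, so
$$e(2s)\le72k^2d^2\frac{\ln s}s+\frac{e(s)}4.$$
If $p>1/2$, this inequality holds trivially because $e\le1$. Induction from $s=2$ gives $e(s)\le288k^2d^2(\ln s)/s$ for all powers of two $s\ge2$.

For $r\ge5$, choose such an $s$ with $2s+1\le r\le4s$. By (1), the distance from $\mathcal J$ to $\mathrm{LOCC}_r$ is at most $1152k^2d^2(\ln r)/r$. For $r\le4$ the theorem is trivial. ∎

## 4. Proof of Theorem 2

Fix a test. By Theorem 1, it suffices to approximate its optimum over $\mathrm{LOCC}_r$ for an explicit $r=\mathrm{poly}(D/\varepsilon)$.

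Define $w_t$ as we defined $u_t$, but using $\mathrm{LOCC}_t$, and restrict it to tuples of density matrices. Conditioning on the first message gives
$$w_{t+1}=\max_i\operatorname{Cav}_i w_t,$$
where $\operatorname{Cav}_i$ is the concave envelope in variable $i$. The required optimum is $D\,w_r(I/d_0,\dots,I/d_k)$.

Both $w_t$ and $\operatorname{Cav}_iw_t$ are suprema of protocol values on $\omega_A$. Since $\|\sqrt B-\sqrt{B'}\|_{\rm op}\le\|B-B'\|_{\rm op}^{1/2}$, each changes by at most $2\sqrt\eta$ when one variable moves by $\eta$ in operator norm.

Call two $d_i\times d_i$ matrices *close* if the real and imaginary parts of corresponding entries differ by at most $\eta/(2d_i)$. Choose a grid of $(d_i/\eta)^{O(d_i^2)}$ rational density matrices, including $I/d_i$, such that every density matrix is close to a grid point.

Run the recursion on the product grid. Replace $\operatorname{Cav}_i$ by the linear program over distributions on grid $i$ whose mean is close to $A_i$, and round values to precision $\eta$. Rounding an exact decomposition gives a feasible solution. Conversely, a feasible solution decomposes a matrix within $\eta$ of $A_i$. Each level therefore adds error at most $3\sqrt\eta$, and $\eta=\Theta((\varepsilon/(rD))^2)$ suffices.

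For an ensemble $(p_o,\rho_o)$ we have $w_0(A)=\max_o p_o\operatorname{tr}(\rho_o\bigotimes_iA_i)$, which gives the stated running time. For a general test, $w_0$ can be approximated using a finite net of local channels. Finally, (1) computes the distance to $\overline{\mathrm{LOCC}}$ using a finite net of tests. ∎

## 5. The lower bound

The hard instrument has about $d^2$ stages. In each stage, Alice's measurements drive a walk through nearly $1/\varepsilon$ disjoint sets, and Bob may stop the walk at a secret step. We show that a simulation must visit many of these sets in a typical stage, and that it cannot run many stages at once.

We may assume $\gamma<1$. Fix an integer $N$ with $3/(N+3)<\gamma$, and put $\alpha=1/(16N)$. Fix $0<\zeta\le\alpha/32$ with $h_2(2\zeta)<\gamma$, where $h_2$ is the binary entropy.

It suffices to argue along an arbitrary sequence with $d\to\infty$ and $\varepsilon\to0$. Constants may depend on $N$ and $\zeta$, and "whp" means with probability $1-o(1)$. Set
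$$m=\lfloor\varepsilon^{-1/(N+3)}\rfloor,\quad n=m^N,\quad\lambda=m\sqrt n,\quad M=mn,\quad\delta^2=\varepsilon\ln^3(1/\varepsilon).$$
Then
$$\lambda\delta\ln M=o(1).\tag{5}$$
Let $K=2^L$ be the largest power of two with $(N+2)K\le d^2-1$. Let $C_1,\dots,C_n$ be the cosets of $m\mathbb Z^N$ in $\mathbb Z^N$.

### 5.1 The instrument

We first describe a classical process. Its stages are indexed by $j\in\{0,1\}^L$ in lexicographic order. For each stage, Bob holds a triple $(J,y,\sigma)$. Here $J\in[n]$, $\sigma=\pm1$, and $y$ indexes a *probe* $\psi_y\in[-1,1]$, a function of the public history specified below.

Stage $j$ starts a walk at $0\in\mathbb Z^N$. For $s=1,\dots,n$:

1. Alice rounds each coordinate randomly and without bias to an adjacent integer in the residue class specified by $C_s$. She announces the new position, which lies in $C_s$.
2. Bob stops the walk with probability $\mathbf 1[J=s]\,(1+\sigma\psi_y/2)/2$.

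Let $Z_j$ be the final position. Put $b_j=1$ if Bob stopped the walk, and $b_j=-1$ otherwise. Alice ends the stage by announcing a fair sign $a_j$.

The probes for stage $j$ carry a probability distribution $(q_y)$, which gives weight $1/3$ to each of three groups.

- **Constant probe.** This is the function $1$.
- **Order probes.** Choose $\ell\in[L]$ uniformly. If $j_\ell=1$, use $a_i$, where $i$ is uniform among strings beginning with $j_{<\ell}0$. Otherwise use $1$.
- **Position probes.** Use the sine and cosine of $2\pi\xi S_u/(2M+1)$, where $S$ is the current position, $u\in[N]$, and $\xi$ is an integer with $|\xi|\le M$. The weights are proportional to $1/(1+|\xi|)$.

Under the *prior*, all of Bob's variables are independent, $J$ and $\sigma$ are uniform, and $y\sim q$. Consider the vector
$$x=(Z_j/\lambda,\ a_j,\ a_jb_j)_j\in\mathbb R^{(N+2)K}.$$
Its running value uses current walk positions and has zeros for undrawn signs. This is a martingale that moves only at Alice's steps. Its increments have length $O(1)$, and $\mathbb E|x|^2=O(K)$.

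Let $\tau=\operatorname{tr}/d$. A uniformly random traceless Hermitian matrix $Y$ with $\tau(Y^2)=1$ has expected operator norm $O(1)$, by the standard GUE norm bound. Averaging over isometries, we can therefore fix a linear isometry $\mathsf H$ from $\mathbb R^{(N+2)K}$ into the traceless Hermitian matrices, with norm $\tau(Y^2)^{1/2}$, such that $\mathbb E\|\mathsf H(x)\|_{\rm op}=O(\sqrt K)$. Put
$$X(x)=I+\kappa\mathsf H(x),\qquad\kappa=\frac1{\sqrt K\ln(1/\varepsilon)}.$$

Now modify the process so that Alice *freezes* as soon as $\|X-I\|_{\rm op}>1/4$. From then on her walks do not move and her signs are $0$. By Doob's inequality, freezing has probability $o(1)$. One step changes $X$ by $O(\kappa\sqrt d)=o(1)$ in operator norm, so the spectrum of $X$ always lies in $[1/2,3/2]$. From here on, $x$ refers to the modified process.

The quantum protocol realizes this process as follows.

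- When $X$ is to move to $X_i$ with probability $p_i$, Alice measures her input with Kraus operators $\sqrt{p_i}\,X_i^{1/2}X^{-1/2}$.
- Bob's input has a basis indexed by the list $g$ of his triples. His Kraus operators are diagonal, with entries the square roots of the prescribed probabilities.

The instrument $\mathcal J$ outputs the entire transcript $w$ and both quantum systems.

We use one input state. Alice's input is maximally entangled with a reference. Bob's input and a second reference are in the state $\sum_g\sqrt{\Pr(g)}\,|g\rangle|g\rangle$, with $g$ distributed according to the prior. This reproduces the classical process, and each outcome $w$ leaves a pure state $\Omega_w$. In this state:

- Alice's reference marginal is $X(x(w))^{\mathsf T}/d$.
- For a stage with $b_j=-1$, the variable $J$ is uniform.
- Given $J$, the pair $(y,\sigma)$ has density $1+\sigma b_j\psi_y/2$ relative to its prior.

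In the last statement and below, position probes are evaluated at $S$, defined as $Z_j$ if $b_j=1$, and as the position after step $J$ otherwise.

### 5.2 Martingales in a simulation

Suppose an $r$-round protocol is within $\varepsilon$ of $\mathcal J$. Pad all branches to length $r$, run it on the input above, and measure Bob's reference to obtain $g$. Probabilities now refer to this experiment. The law of $(w,g)$ is within $\varepsilon$ of the ideal law in total variation.

Let $\mathcal F_t$ be generated by the first $t$ messages. Conditional on them, the state is a product between Alice's side and Bob's side, references included. Hence Alice's reference marginal is a martingale that is constant in Bob's rounds. Likewise, each of Alice's messages is independent of $g$ given the preceding messages.

For a filtration and a terminal random vector $\xi$, let $\xi_t$ denote its conditional expectations, and let $\Delta\xi_t=\xi_t-\xi_{t-1}$. Define
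$$\|\xi\|_{\mathsf B}^2=\mathbb E\sum_{t:\text{ Bob speaks}}|\Delta\xi_t|^2,$$
and define $\|\xi\|_{\mathsf A}$ similarly. Both are seminorms bounded by the $L^2$ norm.

**Lemma 6.** Let $\tau$ be the normalized matrix trace, or expectation on a finite probability space, and put $|Y|^2=\tau(Y^2)$. Let $A_t\ge0$ be a martingale with $A_0=I$ and $\tau A_t=1$ that is constant in Bob's rounds. Let $X$ be measurable at time $r$, with $\tau X=1$ and spectrum in $[1/2,3/2]$. If $0<h\le1/2$ and $\mathbb E|\sqrt X-\sqrt{A_r}|^2\le h$, then $\|X\|_{\mathsf B}^2=O(h\ln(1/h))$. The same holds with the parties exchanged.

*Proof.* Put $\Phi_t=\tau[X_t(\ln X_t-\ln(A_t+hI))]$. Joint convexity of relative entropy makes $\Phi_t$ a submartingale, and $\Phi_0\ge-h$. The function $x\ln x-x^2/3$ is convex on $[1/2,3/2]$. So in a round of Bob's, the conditional expected increase of $\Phi_t$ is at least the conditional expectation of $|\Delta X_t|^2/3$. Thus $\|X\|_{\mathsf B}^2\le3(\mathbb E\Phi_r+h)$.

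For $x\in[1/2,3/2]$ and $a\ge0$,
$$x\ln\frac{x}{a+h}-x+a\le O(\ln(1/h))\,(\sqrt x-\sqrt a)^2.$$
Indeed, for $a\ge1/4$ the left side is at most $(x-a)^2/a$. For $a<1/4$ the square on the right is bounded below.

Sum this inequality with the nonnegative weights $\tau(\Pi_x\Pi'_a)$, where $\Pi_x$ and $\Pi'_a$ are the spectral projections of $X$ and $A_r$ (the Nussbaum–Szkoła device). This gives $\mathbb E\Phi_r=O(h\ln(1/h))$. ∎

The simulation passes the test "project onto $\Omega_w$" with probability at least $1-\varepsilon$. Fidelity cannot decrease under channels, and Hölder's inequality gives $\|\sqrt\rho\sqrt{\rho'}\|_1^2\le\operatorname{tr}\sqrt\rho\sqrt{\rho'}$ for states. Consequently
$$\mathbb E\operatorname{tr}(\sqrt\rho-\sqrt{\rho_w})^2\le2\varepsilon.\tag{6}$$
Here $\rho$ can be Alice's reference marginal given $\mathcal F_r$, or the law of any one of Bob's triples given $\mathcal F_r$. The state $\rho_w$ is its ideal counterpart.

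**Alice's constraints.** Lemma 6 and (6) give $\|x\|_{\mathsf B}^2=O(K\delta^2)$. Let $\hat x_t$ be the martingale $\mathbb E[x\mid\mathcal F_t]$ with its increments in Bob's rounds deleted. Then
$$\mathbb E|\hat x_r-x|^2=O(K\delta^2).\tag{7}$$
It remains a martingale if any part of $g$ is added to the filtration, because Alice's messages are conditionally independent of $g$.

**Bob's constraints.** Choose a stage $j$ uniformly, independently of the experiment. Write $b=b_j$, let $J$ be that stage's secret step, and let $\mathcal G_t$ be generated by $\mathcal F_t$, $j$ and $J$. Conditional expectations and seminorms now refer to $\mathcal G_t$.

The conditional density of $(y,\sigma)$ is constant in Alice's rounds. In (6), replace the ideal marginal of $J$ by the actual one. By the triangle inequality, this at most doubles the Hellinger distance. Lemma 6 therefore applies for each $j$, with $h=8\varepsilon$ and $X=1+\sigma b\psi_y/2$, and gives
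$$\mathbb E_j\sum_yq_y\|b\psi_y\|_{\mathsf A}^2=O(\delta^2).\tag{8}$$

Let $z_t$ be $\lambda$ times the block of $\hat x_t$ corresponding to $Z_j/\lambda$. We have
$$\mathbb E|z_r-Z_j|=O(\lambda\delta),\qquad\mathbb E\sum_t|\Delta z_t|^2\le\mathbb E|Z_j|^2=O(\lambda^2+\varepsilon M^2)=O(\lambda^2).\tag{9}$$

### 5.3 Alice must arrive before Bob reveals a stop

Put $\beta_t=\Pr(b=-1\mid\mathcal G_t)$. A point is *near* a coset if its sup-norm distance from it is less than $1/2$. A point is near at most one coset.

**Lemma 7.** Whp, $z_t$ is near $C_J$ at every time $t$ with $\beta_t\le\alpha$.

*Proof.* Let $\nu$ be the first time at which
$$\beta_t\le\alpha\quad\text{and}\quad\Pr(\|S-z_t\|_\infty\ge1/2\mid\mathcal G_t)\ge1/2.$$
On $\{\nu\le r\}$, one of the $2N$ coordinate half-spaces at distance $1/2$ from $z_\nu$ contains $S$ with conditional probability at least $1/(4N)$. Call it $Q$. For $t\ge\nu$, put
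$$f_t=\mathbb E[b\mathbf 1_Q(S)\mid\mathcal G_t],$$
and let $D_t$ be the distance from $z_t$ to $Q$. Then $f_\nu\ge1/(4N)-2\alpha=1/(8N)$ and $D_\nu=1/2$.

Both $f_t^+$ and $D_t$ are nonnegative submartingales, and $D_t$ moves only in Alice's rounds. If $f_r>0$, then $Z_j=S\in Q$, so $f_r^+D_r\le|z_r-Z_j|$. Expanding the increments of the product $f_t^+D_t$ gives
$$\frac{\Pr(\nu\le r)}{16N}\le\mathbb E|z_r-Z_j|+\mathbb E\sum_{t>\nu}|\Delta f_t|\,|\Delta z_t|.\tag{10}$$

Each coordinate of $S$ is an integer in $[-M,M]$. The normalized Fourier coefficients of any interval in $\mathbb Z_{2M+1}$ have modulus at most $1/(1+|\xi|)$ for $|\xi|\le M$. So, whichever $Q$ was chosen,
$$|\Delta f_t|\le O(\ln M)\sum_yq_y|\Delta(b\psi_y)_t|.$$
By Cauchy–Schwarz, (8) and (9), the right side of (10) is $O(\lambda\delta\ln M)$. This is $o(1)$ by (5).

Also $S\in C_J$ whp, since this holds in the ideal process unless Alice freezes. By Doob's inequality, whp $\Pr(S\notin C_J\mid\mathcal G_t)<1/2$ for all $t$. If this holds and $\nu>r$, then at any time with $\beta_t\le\alpha$, some possible value of $S$ lies in $C_J$ and satisfies $\|S-z_t\|_\infty<1/2$. ∎

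### 5.4 Stages must be mostly sequential

**Lemma 8.** Let $u,v\in\{0,\pm1\}$ be terminal random variables with $u^2=1$ whp. If $\|u\|_{\mathsf B}$, $\|v\|_{\mathsf A}$ and $\|uv\|_{\mathsf A}$ are $o(1)$, then $\max_t(1-u_t^2)|v_t|\to0$ in probability. The same holds with the parties exchanged.

*Proof.* We have
$$(uv)_t-u_tv_t=\mathbb E\Big[\sum_{s>t}\Delta u_s\Delta v_s\Bigm|\mathcal G_t\Big],\qquad\mathbb E\sum_s|\Delta u_s\Delta v_s|\le\|u\|_{\mathsf B}+\|v\|_{\mathsf A}.$$
By Doob's inequality, $(uv)_t-u_tv_t\to0$ in probability, uniformly in $t$. The same holds for $(u^2v)_t-u_t(uv)_t$, by using the pair $(u,uv)$. It also holds for $v_t-(u^2v)_t$, because $u^2=1$ whp. Combining the three statements proves the lemma. ∎

Let $t_i$ be the first time the $a_i$-coordinate of $\hat x_t$ has modulus at least $1/2$, or $\infty$ if there is none. For a binary string $p$ of length less than $L$, let $c_p$ be the least value such that $t_i\le c_p$ for at least a $1-\zeta^2$ fraction of the stages $i$ beginning with $p0$.

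- Stage $j$ is *active at time $t$* if $t<t_j$, and at most $\zeta L$ levels $\ell$ have $j_\ell=1$ and $c_{j_{<\ell}}>t$. For each $j$, this event is $\mathcal F_t$-measurable.
- Stage $j$ is *regular* if at most $\zeta L$ levels $\ell$ have $j_\ell=0$ and $t_j>c_{j_{<\ell}}$.

In every execution, Markov's inequality shows that at most a $\zeta$ fraction of the stages are irregular.

If $j$ is regular and active at $t$, then $j_\ell=\mathbf 1[c_{j_{<\ell}}\le t]$ at all but $2\zeta L$ levels. The set of exceptional levels determines $j$ bit by bit. So at most $K^{h_2(2\zeta)}$ regular stages are active at any one time. Writing $R_j$ for the number of times at which $j$ is active, we obtain
$$\sum_{j\text{ regular}}R_j\le(r+1)K^{h_2(2\zeta)}.\tag{11}$$

**Lemma 9.** With probability at least $1/4$, there is a time $t$ at which $j$ is active, $z_t$ is near $C_J$, and $\beta_t>\alpha/2$.

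*Proof.* By optional stopping, the probability that $b=1$ and $\beta_t\ge7/8$ for some $t$ is at most $1/8$. So with probability at least $3/8-o(1)$, we have $b=1$ and $\beta_t<7/8$ for all $t$. We work on this event, discarding further events of probability $o(1)$.

In the ideal process, $b$ is fair and independent of $J$, so whp $\beta_0>\alpha/2$. Let $t+1$ be the first time that $\beta$ is at most $\alpha/2$. By (8), whp none of Alice's rounds changes $\beta$ by more than $\alpha/2$. Take $t^*=t$ if Alice speaks in round $t+1$, and $t^*=t+1$ otherwise. Then
$$\beta_{t^*}\le\alpha,\qquad\hat x_{t^*}=\hat x_t.$$
By Lemma 7, $z_t$ is near $C_J$. It remains to show that $j$ is active at $t$.

Sample $(\ell,i)$ afresh as in the order probes, and add it to the initial $\sigma$-field. On the event $j_\ell=1$, the subprobability law of $i$ is dominated by the uniform law. By (7), each of $a_i$, $a_j$ and $a_jb$ is therefore within $o(1)$ in $L^2$ of its coordinate in $\hat x_r$. So each has $\mathsf B$-seminorm $o(1)$. By Doob's inequality, its conditional expectations track that coordinate of $\hat x$ uniformly in time, up to $o(1)$ in probability.

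Apply Lemma 8 with $(u,v)=(a_i,b)$, using (8), and taking $u=1$ when $j_\ell=0$. Since $\mathbb E[b\mid\mathcal G_{t^*}]\ge1/2$, whp $j_\ell=1$ implies $t_i\le t$. By Markov's inequality over $(\ell,i)$, whp at most $\zeta L$ levels have $j_\ell=1$ and $c_{j_{<\ell}}>t$.

Finally, apply Lemma 8 with the parties exchanged and $(u,v)=(b,a_j)$. For every $s\le t$,
$$1-\mathbb E[b\mid\mathcal G_s]^2=4\beta_s(1-\beta_s)\ge\alpha/4.$$
Hence whp the $a_j$-coordinate of $\hat x_s$ has modulus below $1/2$ for all $s\le t$. This means $t<t_j$. ∎

### 5.5 Proof of Theorem 3

Let $V_j$ be the set of $s\in[n]$ such that $z_t$ is near $C_s$ at some time when $j$ is active. It is determined by $j$ and the messages, and $|V_j|\le R_j$.

Stop at the first time described in Lemma 9. At that time, $b=-1$ has conditional probability greater than $\alpha/2$. Hence
$$\Pr(b=-1,\ J\in V_j)\ge\alpha/8.$$

On the other hand, (6) shows that on $\{b=-1\}$ the law of $J$ given $j$ and all messages is uniform, up to expected total variation $O(\sqrt\varepsilon)$. Therefore
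$$\frac\alpha8\le\zeta+\frac1{nK}\,\mathbb E\sum_{j\text{ regular}}R_j+o(1).$$
Since $\zeta\le\alpha/32$, inequality (11) gives
$$r+1\ge\frac\alpha{16}\,nK^{1-h_2(2\zeta)}=\Omega\big(\varepsilon^{-N/(N+3)}\,d^{\,2(1-h_2(2\zeta))}\big).$$
By the choice of $N$ and $\zeta$, the right side eventually exceeds $(d^2/\varepsilon)^{1-\gamma}+1$. ∎
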